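\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=magenta,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\cO}{\mathscr{O}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ra}{\longrightarrow}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ha}{Ha}
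\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{The Hasse divisor on the moduli of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The non-ordinary locus in the minimal compactification of the moduli space of abelian varieties is an ample divisor. Its affine complement detects which degenerations are ordinary.

In this paper, we prove the analogous statement for varieties with trivial canonical class, in every dimension and every characteristic $p>0$. Each normal moduli space of finite type of such polarized varieties has a projective compactification on which a power of the Hodge bundle is ample, and on which the Hasse invariant vanishes exactly at the limits of non-ordinary degenerations. The ordinary locus therefore has a canonical affine completion of finite type. The construction applies geometric invariant theory to the Frobenius splitting, and needs neither resolution of singularities nor semistable reduction.

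More generally, for any family of Frobenius split projective varieties, we show that finitely many functions on the base decide whether the splitting has good reduction. We deduce purity and isotriviality theorems which allow arbitrary singular fibers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Moduli of varieties with trivial canonical class}

Let $X$ be a smooth projective variety of dimension $d\geq 1$ with trivial canonical bundle. Over $\mathbf{C}$, the global geometry of the moduli space of such polarized varieties is governed by the Hodge bundle $\lambda$, whose fiber is $H^0(X,\omega_X)$. Viehweg \cite{Viehweg} proved that $\lambda$ is ample. Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} recently constructed a Baily--Borel compactification to which it extends amply. Their proof rests on period maps and o-minimal geometry.

In characteristic $p>0$, the bundle $\lambda^{p-1}$ has a distinguished section, the Hasse invariant $\Ha$. It is nonzero at $X$ precisely when $X$ is \emph{$1$-ordinary}, that is, when Frobenius acts bijectively on $H^d(X,\cO_X)$. Achinger and Zdanowicz \cite{AZ} used the unique $F$-splitting of such an $X$ to build a Serre--Tate theory modulo $p^2$. The local theory has since been taken much further, see \cite{BT,Takamatsu}.

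They also pointed out that the basic global fact available for abelian varieties, the ampleness of the non-ordinary divisor, had no known counterpart in their setting \cite[\S 1.6]{AZ}. The purpose of this paper is to supply that counterpart, including a description of the part of the boundary which lies off the divisor.

\subsection{The case of abelian varieties}

Let $A_g^*$ be the minimal compactification, in characteristic $p$, of the moduli space of principally polarized abelian varieties \cite{FC}. It has the following properties.
\begin{itemize}
\item A power of $\lambda$ extends to an ample line bundle on $A_g^*$, and a power of $\Ha$ extends to a section of it. Hence the locus $\{\Ha\neq 0\}$ is \emph{affine}.
\item An abelian variety over a discretely valued field specializes into this locus if and only if its potential semi-abelian reduction is \emph{ordinary}.
\item Consequently, a family over a complete curve with ordinary reduction everywhere is \emph{isotrivial}. This is Raynaud's theorem \cite[Chapter~XI]{MB}.
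\end{itemize}
The proofs use theta functions and the semistable reduction theorem. For general $X$ neither tool is at hand, and one first has to say what ordinary reduction means.

\subsection{Ordinary reduction and the Hasse divisor}
\label{ss:intro-main}

Fix an algebraically closed field $k$ of characteristic $p$. By a \emph{valued field} $(K,V)$ we mean an algebraically closed extension $K$ of $k$ together with a valuation ring $V\supseteq k$ of $K$, of any rank.

A \emph{model} of $X/K$ is a flat projective $V$-scheme $\cX$ with generic fiber $X$. No condition is put on its singularities. The image $H(\cX)$ of $H^d(\cX,\cO_\cX)$ in $H^d(X,\cO_X)$ is a free $V$-module of rank one, and Frobenius maps it to itself.

\begin{defin}\label{def:ord}
The model $\cX$ is \emph{ordinary} if Frobenius is bijective on $H(\cX)$. The variety $X$ has \emph{ordinary reduction} if it has an ordinary model.
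\end{defin}

For instance, a model is ordinary if Frobenius is bijective on $H^d(\cX_0,\cO_{\cX_0})$, where $\cX_0$ is the special fiber. This covers $1$-ordinary good reduction, the Tate curve, and the degeneration of a Calabi--Yau hypersurface in projective space to the coordinate hyperplanes.

By a \emph{modular family} we mean a smooth proper family of polarized varieties with trivial canonical class over a normal integral algebraic stack $\cM$, such that
\begin{enumerate}[(i)]
\item $\cM$ is of finite type over $k$ and has finite diagonal,
\item each polarized variety over $k$ occurs at only finitely many points of $\cM$.
\end{enumerate}
Here a polarization is a fiberwise ample section of the relative Picard functor. We write $M$ for the coarse moduli space \cite{KM}. The main example of $\cM$ is the normalization of any integral, locally closed substack of finite type of the moduli stack of all such polarized varieties. Its diagonal is affine, and it is proper by \cite{MM}.

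\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro-main}
For every modular family, there exist a normal projective variety $\ov M$ containing $M$ as a dense open subset, an integer $n>0$, an ample line bundle on $\ov M$ extending $\lambda^{(p-1)n}$, and a section $h$ of it extending $\Ha^n$, with the following property. For every valued field $(K,V)$ and every $x\in\cM(K)$,
\[
X_x\text{ has ordinary reduction}\quad\Longleftrightarrow\quad x\text{ specializes to a point of }M^*=\{h\neq 0\}.
\]
The open subset $M^*$ is affine and does not depend on any choices.
\end{thm}

In particular, the $1$-ordinary locus of $M$ is quasi-affine. The theorem makes no assumption on $p$, on crystalline torsion, or on liftability. Its main content is the displayed equivalence. The left-hand side quantifies over all models of $X_x$, which do not form a bounded family, whereas the right-hand side is a finite set of inequalities.

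The role of the Hasse invariant in the canonical bundle formula was identified by Das and Schwede \cite{DasSchwede}. For further results on that formula in characteristic $p$, see \cite{Benozzo}.

\subsection{\texorpdfstring{Invariants of $F$-splittings}{Invariants of F-splittings}}

The heart of Theorem~\ref{thm:intro-main} is a statement about arbitrary $F$-split varieties.

\begin{defin}\label{def:good}
Let $X$ be an integral projective variety over a valued field $(K,V)$, and let $\sigma$ be an $F$-splitting of $X$. A \emph{good chart} for $(X,\sigma)$ is a smooth affine $V$-scheme $\Spec A$ with nonempty special fiber, whose generic fiber is an open subset of $X$, such that $\sigma(A)\subseteq A$.
\end{defin}

A $1$-ordinary variety with trivial canonical class has ordinary reduction if and only if its $F$-splitting has a good chart (Theorem~\ref{thm:ordinary}).

\begin{thm}[Theorem~\ref{thm:finite}]\label{thm:intro-finite}
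Let $S$ be of finite type over $k$, and let $X/S$ be flat and projective, with geometrically integral fibers and a relative $F$-splitting $\sigma$. There exist functions $j_1,\ldots,j_n\in\Gamma(S,\cO_S)$ such that, for every valued field $(K,V)$ and every $s\in S(K)$,
\[
(X_s,\sigma_s)\text{ has a good chart}\quad\Longleftrightarrow\quad j_1(s),\ldots,j_n(s)\in V.
\]
\end{thm}

Let us outline the proof. The section ring $R=\bigoplus H^0(X,L^m)$ of an ample line bundle carries two kinds of tensors: the products $R_a\otimes R_b\to R_{a+b}$, and the maps $\sigma\colon R_{pm}\to R_m$. The functions $j_i$ are polynomial invariants of these tensors under the group $\prod\GL(R_m)$.

Suppose that all invariants are integral. Then $R$ has compatible lattices in any bounded range of degrees (\S\ref{s:inv}). Passing to a limit, we obtain a valuation ring of $K(X)$ which is preserved by $\sigma$. The identity $\sigma(1)=1$ forces this valuation to have no defect, and so it comes from a good chart (\S\ref{s:val}). This step takes the place of resolution of singularities. Finally, a good chart is described by finitely many data, and a compactness argument shows that finitely many invariants suffice (\S\ref{s:finite}).

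\subsection{Application to purity and isotriviality}

Since $M^*$ is affine, ordinary reduction can be checked in codimension one on a normal base (Corollary~\ref{cor:purity}). We also obtain the following form of Raynaud's theorem.

\begin{thm}[Corollary~\ref{cor:isotriv}]
Let $\cX\to B$ be a flat projective morphism onto a proper variety, whose general fiber is a variety with trivial canonical class of dimension $d$. If Frobenius is bijective on $H^d(\cX_b,\cO_{\cX_b})$ for all $b\in B(k)$, then all smooth closed fibers are isomorphic.
\end{thm}

The closest earlier results are the isotriviality theorem of \cite[\S 9]{AZ}, for $2$-ordinary families over simply connected bases without one-forms, and that of Patakfalvi and Zdanowicz \cite{PZ}, for normal total spaces with $-K_{\cX/B}$ semiample. Here nothing is assumed about the canonical class or the singularities of $\cX$.

\subsection{Future directions}

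\emph{1.} We do not prove that $\ov M$ is independent of choices along $\{h=0\}$. Thus $M^*$ is only the ordinary part of an expected Baily--Borel compactification. The arguments of \S\ref{s:val} use $\sigma(1)=1$ in an essential way.

\emph{2.} We do not know whether a variety with ordinary reduction has a \emph{projective} model with $F$-split special fiber.

\emph{3.} It is natural to ask whether the modular Frobenius lifting of \cite{AZ} extends to $M^*$. The unobstructedness conjecture of that paper is not addressed here.

\subsection{Notation and conventions}

Varieties are integral. A \emph{variety with trivial canonical class} is smooth and projective, of dimension $d\geq 1$, with $\omega_X\simeq\cO_X$.

For a $k$-morphism $X\to S$, we write $X'=F_S^*X$. A \emph{relative $F$-splitting} is an $\cO_{X'}$-linear map $\sigma\colon F_{X/S,*}\cO_X\to\cO_{X'}$ with $\sigma(1)=1$. Over a perfect ring, we identify it with an additive map $\sigma\colon\cO_X\to\cO_X$ satisfying $\sigma(f^pg)=f\sigma(g)$ and $\sigma(1)=1$.

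For a valued field $(K,V)$, we denote by $\fm$ the maximal ideal and by $v\colon K^\times\to\Gamma$ the valuation. The ring $V$ is perfect and strictly henselian, and $\Gamma$ is divisible. We shall use Robinson's model completeness theorem \cite{Robinson} in the following form.

\begin{thm}[Robinson]\label{thm:robinson}
Let $(K,V)\subseteq(K',V')$ be valued fields with $V'\cap K=V\neq K$. Let $D$ be a finitely generated $K$-algebra, and let $c_1,\ldots,c_n\in D$. If some $K$-homomorphism $D\to K'$ sends all $c_i$ into $V'$, then some $K$-homomorphism $D\to K$ sends all $c_i$ into $V$.
\end{thm}

\section{\texorpdfstring{Invariants of $F$-splittings}{Invariants of F-splittings}}
\label{s:inv}

\noindent
In this section we define the invariants and interpret their integrality in terms of lattices.

\subsection{Construction}
\label{ss:constr}

Let $f\colon X\to S$ be a flat projective morphism of noetherian $k$-schemes, with geometrically integral fibers. Let $\sigma\colon F_{X/S,*}\cO_X\to\cO_{X'}$ be an $\cO_{X'}$-linear map. Let $L$ be a relatively ample line bundle such that
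\begin{equation}\label{eqn:van}
H^i(X_s,L^m)=0\quad\text{for all }i,m>0\text{ and all }s\in S.
\end{equation}
This condition is automatic if $\sigma$ is a splitting \cite{MR}.

The sheaves $R_m=f_*L^m$ are then locally free and commute with base change, and $R_0=\cO_S$. We assume that their ranks $r_m$ are constant. The Frobenius twist of $L$ pulls back to $L^p$ under $F_{X/S}$, so we have $\cO_S$-linear maps
\begin{equation}\label{eqn:tensors}
R_a\otimes R_b\ra R_{a+b},\qquad \sigma\colon R_{pm}\ra F_S^*R_m.
\end{equation}

Put $W_m=k^{r_m}$, and write $W_m^{(e)}$ for its $e$-th Frobenius twist. For $N\geq 1$, the reductive group $G_N=\prod_{m=1}^N\GL(W_m)$ acts linearly on
\[
T_N=\bigoplus_{\substack{a,b\geq 1\\ a+b\leq N}}\Hom(W_a\otimes W_b,W_{a+b})\ \oplus\bigoplus_{0\leq pm\leq N}\Hom(W_{pm},W_m^{(1)}),
\]
where $W_0=k$ is the trivial representation. A local choice of bases of $R_1,\ldots,R_N$ turns \eqref{eqn:tensors} into a point of $T_N$, well defined up to $G_N$. Hence every $I\in k[T_N]^{G_N}$ defines a function
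\[
I(X,L,\sigma)\in\Gamma(S,\cO_S).
\]
We call these functions the \emph{invariants of level $N$}. They commute with base change, and they do not change if $L$ is twisted by a line bundle from $S$. An invariant of level $N$ is also one of level $N+1$.

We recall two consequences of geometric reductivity \cite[Appendix to Chapter~1]{MFK}. First, $k[T_N]^{G_N}$ is finitely generated. Second, given an equivariant surjection of $k$-algebras with a rational action of a reductive group, every invariant of the target has a power which lifts to an invariant.

\subsection{Stable lattices}

Let $(K,V)$ be a valued field and take $S=\Spec K$. We regard $\sigma$ as an additive map $R_{pm}\to R_m$.

\begin{defin}
A \emph{stable lattice of level $N$} is a collection of $V$-submodules $\Lambda_m\subseteq R_m$ for $0\leq m\leq N$, each spanned by a $K$-basis of $R_m$, such that
\[
\Lambda_0=V,\qquad \Lambda_a\Lambda_b\subseteq\Lambda_{a+b}\quad(a+b\leq N),\qquad\sigma(\Lambda_{pm})\subseteq\Lambda_m\quad(pm\leq N).
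\]
\end{defin}

The next statement is a form of semistable reduction in invariant theory, cf.\ \cite{Seshadri,Burnol}. We include a proof because $V$ has arbitrary rank.

\begin{prop}\label{prop:lattice}
A stable lattice of level $N$ exists if and only if all invariants of level $N$ lie in $V$.
\end{prop}

\begin{proof}
Write $G=G_N$ and $T=T_N$, and let $x\in T(K)$ be the point given by some choice of bases. A stable lattice exists if and only if $gx\in T(V)$ for some $g\in G(K)$. In that case the invariants lie in $V$.

For the converse we may assume $V\neq K$. Let $B$ be the image of the equivariant map $V[T]\to K[G]$ induced by $g\mapsto gx$. Suppose that $B=\fm B$. Then $c^{-1}\in B$ for some nonzero $c\in\fm$. This element is $G$-invariant, so some power $c^{-n}$ lifts to
\[
V[T]^G=V\otimes_k k[T]^G.
\]
Evaluating the lift at $x$ gives $c^{-n}\in V$, which is absurd.

Therefore $B\neq\fm B$, and there is a valuation ring $V'$ of an algebraic closure of $K(G)$ which contains $B$ and dominates $V$. The generic point $g$ of $G_K$ satisfies $gx\in T(V')$. By Theorem~\ref{thm:robinson}, some $g\in G(K)$ satisfies $gx\in T(V)$.
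\end{proof}

\section{Stable valuation rings and good charts}
\label{s:val}

\noindent
Let $(K,V)$ be a valued field. Let $X/K$ be a projective variety of dimension $d$, with an ample line bundle $L$ and an $F$-splitting $\sigma$. We write $E=K(X)$. The splitting extends to $E$ by the rule $\sigma(f/g)=\sigma(fg^{p-1})/g$. We call a valuation ring $O$ of $E$ \emph{stable} if
\[
O\cap K=V,\qquad\sigma(O)\subseteq O,\qquad\text{and $\fm O$ is the maximal ideal of $O$}.
\]

\subsection{The criterion}

\begin{thm}\label{thm:criterion}
The following are equivalent:
\begin{enumerate}[(i)]
\item $(X,\sigma)$ has a good chart.
\item The invariants of $(X,L,\sigma)$ of all levels lie in $V$.
\item $E$ has a stable valuation ring.
\end{enumerate}
\end{thm}

All three conditions hold if $V=K$, so we assume $V\neq K$. The implications (ii)$\Rightarrow$(iii) and (iii)$\Rightarrow$(i) are proved in \S\ref{ss:limit} and \S\ref{ss:chart}.

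\begin{proof}[Proof of (i)$\Rightarrow$(ii)]
Condition (i) persists under extensions of valued fields, and (ii) can be checked after such an extension. Passing to a maximal immediate extension, which is again algebraically closed, we may assume that $V$ is maximally complete.

Let $O$ be the local ring of a good chart at a generic point of its special fiber. It is a localization of an \'etale algebra over the Gauss valuation ring of $K(y_1,\ldots,y_d)$. Hence it is a valuation ring with value group $\Gamma$. It is preserved by $\sigma$.

Choose a nonzero rational section $s$ of $L$, and embed $R_m$ in $E$ by dividing by $s^m$. These embeddings are compatible with products and with $\sigma$. Put $\Lambda_m=R_m\cap O$. Since $O$ has value group $\Gamma$, each line in $R_m$ meets $\Lambda_m$ in a free $V$-module of rank one. A torsion-free module of finite rank over a maximally complete valuation ring is a direct sum of modules of rank one \cite[Theorem~12]{Kaplansky}. So $\Lambda_m$ is free of rank $r_m$. The $\Lambda_m$ thus form stable lattices of all levels, and Proposition~\ref{prop:lattice} gives (ii).
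\end{proof}

\subsection{From lattices to valuations}
\label{ss:limit}

The following lemma will be used again in \S\ref{s:ord}.

\begin{lemma}\label{lemma:limit}
Suppose that for every nonempty finite set $\Theta\subseteq E^\times$ there exist a $V$-subalgebra $A_\Theta\subseteq E$ and an $A_\Theta$-submodule $J_\Theta\subseteq E$ such that
\begin{enumerate}[(a)]
\item $A_\Theta$ contains $f$ or $f^{-1}$ for every $f\in\Theta$,
\item $J_\Theta\cap K=V$ and $\sigma(J_\Theta)\subseteq J_\Theta$.
\end{enumerate}
Then $E$ has a stable valuation ring.
\end{lemma}

\begin{proof}
Choose an ultrafilter on the set of all $\Theta$ which contains $\{\Theta:\Theta\supseteq\Theta_0\}$ for every $\Theta_0$. Let $A$ (resp.\ $J$) be the set of $f\in E$ which lie in $A_\Theta$ (resp.\ $J_\Theta$) for almost all $\Theta$ with respect to this ultrafilter. By (a), $A$ is a valuation ring of $E$. By (b), $J$ is an $A$-module with $J\cap K=V$ and $\sigma(J)\subseteq J$. In particular, $A\subseteq J$ and $A\cap K=V$.

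The ideal $\fp=\fm A$ is therefore proper. It is radical because $K$ is algebraically closed, and so it is prime. Let $O=A_\fp$. Its maximal ideal is $\fp$, and $O\cap K=V$.

We claim that $J\subseteq O$. If $f\in J\setminus O$, then $f^{-1}\in\fp$, so $f^{-1}=cg$ with $c\in\fm$ and $g\in A$. Then $c^{-1}=gf\in J\cap K$, a contradiction. It follows that $O=J_\fp$, and this module is preserved by $\sigma$.
\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii)]
By Proposition~\ref{prop:lattice}, there is a stable lattice $\Lambda^N$ of each level $N$. For $0\neq f\in R_m$ and $N\geq m$, put
\[
\nu_N(f)=\max\{v(c): f\in c\Lambda^N_m\}\in\Gamma.
\]
Let $\Gamma^*$ be the ultrapower of $\Gamma$ along a nonprincipal ultrafilter on the set of levels. Let $\nu(f)\in\Gamma^*$ be the class of the sequence $(\nu_N(f))_N$, and put $\nu(0)=\infty$. For homogeneous $f,g$ and $c\in K$ we have
\begin{gather*}
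\nu(cf)=v(c)+\nu(f),\qquad \nu(fg)\geq\nu(f)+\nu(g),\\
\nu(f+g)\geq\min(\nu(f),\nu(g)),\qquad p\,\nu(\sigma f)\geq\nu(f),
\end{gather*}
whenever the degrees allow these expressions to be formed.

Since $\sigma(f^p)=f$, these relations give $\nu(f^p)=p\nu(f)$. For $n\leq q=p^e$, we deduce
\[
q\nu(f)=\nu(f^q)\geq\nu(f^n)+(q-n)\nu(f),
\]
and therefore
\begin{equation}\label{eqn:power}
\nu(f^n)=n\nu(f)\quad\text{for all }n\geq 1.
\end{equation}

For $s\neq 0$ homogeneous of degree $m>0$, define
\[
A_s=\{g/s^n : n\geq 1,\ g\in R_{mn},\ \nu(g)\geq n\nu(s)\}\subseteq E.
\]
This is a $V$-algebra, and $A_s\cap K=V$ by \eqref{eqn:power}. It is preserved by $\sigma$, because $\sigma(g/s^n)=\sigma(gs^{(p-1)n})/s^n$.

Now let $\Theta=\{f_1,\ldots,f_r\}$. Write $f_i=a_i/b_i$, with $a_i,b_i$ homogeneous of the same positive degree. Among the $2^r$ products $\prod_i c_i$ with $c_i\in\{a_i,b_i\}$, choose one, say $s$, on which $\nu$ is smallest. For each $i$, either $sf_i$ or $sf_i^{-1}$ is another of these products. Hence $f_i$ or $f_i^{-1}$ lies in $A_s$. We conclude by Lemma~\ref{lemma:limit}, with $A_\Theta=J_\Theta=A_s$.
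\end{proof}

\subsection{Absence of defect}

The link between $F$-splittings of valuation rings and the Abhyankar property was studied by Datta and Smith \cite{DattaSmith}, by Datta \cite{Datta}, and for complete rings of rank one by Yu \cite{Yu}. Stable valuation rings are analogs of the valuations of log discrepancy zero in \cite{Canton}. We need the following statement, in arbitrary rank.

\begin{prop}\label{prop:defect}
Let $O$ be a stable valuation ring, with valuation $w$. There is a $p$-basis $x_1,\ldots,x_d$ of $E$ with the following properties.
\begin{enumerate}[(a)]
\item On $K[x]$, one has $w(\sum c_\alpha x^\alpha)=\min_\alpha w(c_\alpha x^\alpha)$.
\item The finite separable extension $E/K(x)$ is tamely ramified at $w$.
\item Let $\Phi$ be the splitting of $E$ given by $\Phi(\sum_{0\leq\alpha_i<p}f_\alpha^px^\alpha)=f_0$. Then $\sigma=\Phi(g\cdot-)$ for some $g\in O$.
\end{enumerate}
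\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eqn:ineq}
p\,w(\sigma f)\geq w(f)\quad\text{for all }f\in E.
\end{equation}
Since $\sigma(cf)=c^{1/p}\sigma(f)$ for $c\in K$, the map $\sigma$ preserves the maximal ideal $\fm O$. If $\sigma f\neq 0$, then $\sigma$ sends $f/(\sigma f)^p$ to $1$. So this element is not in $\fm O$, which is \eqref{eqn:ineq}.

For $a\in E$, consider the $E^p$-linear functional $\ell_a(b)=\sigma(ab)^p$ on $E$. If $a\neq 0$, then $\ell_a(1/a)=1$. By comparing dimensions, we see that every functional has this form. Let $P\subsetneq E$ be an $E^p$-subspace, and choose $a\neq 0$ with $\ell_a(P)=0$. For $y\in P$ and $t\in E^p$, inequality \eqref{eqn:ineq} gives
\[
w(t)=w(\ell_a(y+t/a))\geq w(a)+w(y+t/a).
\]
Thus $w(y+t/a)\leq w(t/a)$, and hence $w(y+t/a)=\min(w(y),w(t/a))$. By induction on $\dim P$, the field $E$ has a $w$-orthogonal basis over $E^p$. If $\Delta$ and $\kappa$ denote the value group and the residue field of $O$, this means that
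\[
[\Delta:p\Delta]\cdot[\kappa:\kappa^p]=p^d.
\]

We can therefore choose $x_1,\ldots,x_r$ whose values form a basis of $\Delta/p\Delta$, and units $x_{r+1},\ldots,x_d$ whose residues form a $p$-basis of $\kappa$. The monomials $x^\alpha$ with $0\leq\alpha_i<p$ are orthogonal over $E^p$. So $x$ is a $p$-basis of $E$, and hence a separating transcendence basis over $K$.

Since $\Gamma$ is divisible, the values of $x_1,\ldots,x_r$ are linearly independent over $\mathbf{Z}$ modulo $\Gamma$. Since $V/\fm$ is perfect, the residues of the other $x_i$ are algebraically independent over it. This proves (a).

Let $\Delta_0$ and $\kappa_0$ be the value group and the residue field of $K(x)$. By construction, $\Delta=\Delta_0+p\Delta$ and $\kappa=\kappa_0\kappa^p$. So $[\Delta:\Delta_0]$ is prime to $p$, and $\kappa/\kappa_0$ is separable. The generalized stability theorem \cite[Theorem~1.1]{Kuhlmann} says that a valued function field over a defectless field is defectless if equality holds in Abhyankar's inequality. It applies to $K(x)$, so $E/K(x)$ has no defect. This proves (b).

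For (c), take $g=\sum_{0\leq\alpha_i<p}\sigma(x^\alpha)^px^{-\alpha}$. Then $\Phi(gx^\alpha)=\sigma(x^\alpha)$ for all such $\alpha$, and $g\in O$ by \eqref{eqn:ineq}.
\end{proof}

\subsection{From valuations to good charts}
\label{ss:chart}

We first record that a good chart involves only finitely many data.

\begin{lemma}\label{lemma:spread}
Let $B$ be a noetherian $k$-algebra. Let $Y/B$ be flat and projective, with geometrically integral fibers and a relative $F$-splitting. Let $B\to K$ be a $k$-homomorphism such that $Y_K$ has a good chart.

Then there exist a finitely generated $B$-algebra $D$, elements $c_1,\ldots,c_n\in D$, and a $B$-homomorphism $D\to K$ sending all $c_i$ into $V$, with the following property. For every valued field $(K_1,V_1)$ and every $k$-homomorphism $D\to K_1$ sending all $c_i$ into $V_1$, the $F$-split variety $Y\otimes_BK_1$ has a good chart.
\end{lemma}

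\begin{proof}
A good chart $U$ is smooth, affine and surjective over $V$, and its relative $F$-splitting is a map of finitely presented modules. Hence both descend to a finitely generated $k$-subalgebra $B_0\subseteq V$, and we may assume that the descended scheme $U_0$ is smooth, affine and surjective over $B_0$.

The open immersion $U_K\to Y_K$ descends to an open immersion $(U_0)_D\to Y_D$, compatible with the splittings, over some finitely generated $B\otimes_kB_0$-algebra $D$ mapping to $K$. Let the $c_i$ be the images of generators of $B_0$. For $D\to K_1$ as in the statement, $U_0\otimes_{B_0}V_1$ is a good chart.
\end{proof}

The remaining step follows the approach of Knaf and Kuhlmann to the uniformization of Abhyankar places \cite{KK}.

\begin{proof}[Proof of (iii)$\Rightarrow$(i)]
Take $x$ and $g$ as in Proposition~\ref{prop:defect}. Choose an extension of valued fields $(K',V')$ of $(K,V)$ whose value group contains that of $w$, and elements $t_i\in K'$ of value $w(x_i)$. Put $y_i=x_i/t_i$.

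By part (a), the Gauss valuation of $K'(y)=K'(x)$ agrees with $w$ on $K(x)$. The two valuations therefore have a common extension to the field
\[
E'=E\otimes_{K(x)}K'(x)=K'(X_{K'}).
\]
Let $O'$ be its valuation ring. Tame ramification is preserved by base change, and the Gauss valuation has divisible value group. So part (b) shows that $E'/K'(y)$ is unramified at $O'$ (see \cite[Chapter~5]{EP} for the ramification theory). In other words, $O'$ is a localization of an \'etale $V'[y_1^{\pm1},\ldots,y_d^{\pm1}]$-algebra $A\subseteq O'$.

Every nonzero element of $E'$ is a scalar multiple of a unit of $O'$. After inverting in $A$ a suitable unit of $O'$, we may thus assume that $g\in A$ and that $\Spec A_{K'}$ is open in $X_{K'}$. The special fiber of $\Spec A$ is nonempty because $A\subseteq O'$.

Since $V'$ is perfect, $A$ is free over $A^p$ on the monomials $y^\alpha$ with $0\leq\alpha_i<p$. Hence the base change of $\Phi$ preserves $A$, and so does $\sigma=\Phi(g\cdot-)$. We have found a good chart over $V'$. Lemma~\ref{lemma:spread}, applied to the map $B=K\to K'$, and Theorem~\ref{thm:robinson} now give one over $V$.
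\end{proof}

\section{Ordinary reduction}
\label{s:ord}

\noindent
Let $X$ be a $1$-ordinary variety with trivial canonical class over a valued field $(K,V)$. Choose a generator $u$ of $H^d(X,\cO_X)$ fixed by Frobenius, and let $\eta\in H^0(X,\omega_X)$ be the dual generator. Then $\eta$ is fixed by the Cartier operator $C$, and the unique $F$-splitting of $X$ is
\[
\sigma(f)=C(f\eta)/\eta.
\]
For every model $\cX$, we have $H(\cX)\subseteq Vu$, because this module is finitely generated and stable under Frobenius. The model is ordinary if and only if $H(\cX)=Vu$.

\subsection{Ordinary models and good charts}

\begin{thm}\label{thm:ordinary}
The variety $X$ has ordinary reduction if and only if $(X,\sigma)$ has a good chart. Moreover, $\eta$ generates $\Omega^d_{U/V}$ at the generic points of the special fiber of every good chart $U$.
\end{thm}

\begin{proof}
Let $U=\Spec A$ be a good chart, and let $O$ be its local ring at a generic point of the special fiber. Write $\eta=g\eta_0$, where $\eta_0$ generates $\Omega^d_{O/V}$. The map $\sigma_0(f)=C(f\eta_0)/\eta_0$ generates the module of $p^{-1}$-linear maps $O\to O$, and $\sigma=\sigma_0(g^{1-p}\cdot-)$. So $g^{1-p}\in O$. This element is not in $\fm O$, because $\sigma(1)=1$. Thus $g$ is a unit, which proves the last assertion.

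We now construct an ordinary model. Choose sections $s_0,\ldots,s_n$ spanning a very ample linear system on $X$, such that the ratios $s_i/s_0$ lie in $O$ and include generators of the $V$-algebra $A$. To do so, put the generators over a common denominator $s_0$, and rescale the remaining sections by constants. Let $\cX$ be the closure of $X$ in $\PP^n_V$. Since $A\subseteq V[s_i/s_0]\subseteq O$, we may shrink $U$ so that it is open in $\cX$ and $\eta$ generates $\Omega^d_{U/V}$.

As $V$ is strictly henselian, $U$ has a section $P$. Let $y_1,\ldots,y_d$ be \'etale coordinates which cut out $P$ in a neighborhood of it. Consider the class
\[
[1/(y_1\cdots y_d)]\in H^d_P(\cX,\cO_\cX).
\]
Its image in $H^d(X,\cO_X)$ pairs with $\eta$ to the residue $\pm(\eta/dy_1\wedge\cdots\wedge dy_d)(P)$, which is a unit of $V$. Hence $H(\cX)=Vu$.

Conversely, let $\cX$ be an ordinary model. By Theorem~\ref{thm:criterion}, it is enough to verify the hypothesis of Lemma~\ref{lemma:limit}. Given $\Theta\subseteq E^\times$, let $\cY\subseteq\cX\times(\PP^1)^\Theta$ be the closure of the graph of the functions in $\Theta$. Let $\cA$ be the pullback of $\cO(1,\ldots,1)$. It is generated by the finite set $\Sigma$ of monomial sections. The scheme $\cY$ is flat and projective over $V$ with fibers of dimension $d$, so it is covered by $d+1$ affine open subsets. In particular, $H^d(\cY,-)$ is right exact on quasi-coherent sheaves.

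Let $Z$ be the normalization of $\cY_K$. Pullback to $Z$ and Serre duality give pairings
\[
\langle-,-\rangle\colon H^0(Z,\omega_Z\otimes\cA^n)\times H^d(\cY,\cA^{-n})\ra K,
\]
which satisfy $\langle C\alpha,\gamma\rangle^p=\langle\alpha,F^*\gamma\rangle$. Define
\[
J_n=\{\alpha\in H^0(Z,\omega_Z\otimes\cA^n):\langle\alpha,H^d(\cY,\cA^{-n})\rangle\subseteq V\}.
\]
Then $\Sigma\cdot J_n\subseteq J_{n+1}$ and $C(J_{pn})\subseteq J_n$.

The form $\eta$ is regular on the smooth locus of $Z$. The $V$-submodule $\langle\eta,H^d(\cY,\cO_\cY)\rangle$ of $K$ is finitely generated and closed under $p$-th powers. It contains $1$, because $\cX$ is ordinary and $Z\to X$ is birational. Therefore
\begin{equation}\label{eqn:pairing}
\langle\eta,H^d(\cY,\cO_\cY)\rangle=V.
\end{equation}

We claim that some $s\in\Sigma$ satisfies $c^{-1}s^n\eta\notin J_n$ for all $n\geq 0$ and all nonzero $c\in\fm$. Otherwise, since $\Sigma$ is finite, there is a single pair $(c,n)$ with $c^{-1}s^n\eta\in J_n$ for all $s\in\Sigma$. By right exactness,
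\[
H^d(\cY,\cO_\cY)=\sum_{s\in\Sigma}s^n\cdot H^d(\cY,\cA^{-n}).
\]
So $\langle\eta,H^d(\cY,\cO_\cY)\rangle\subseteq cV$, contradicting \eqref{eqn:pairing}.

For such an $s$, put
\[
A_\Theta=V[s'/s:s'\in\Sigma],\qquad J_\Theta=\{f\in E: fs^n\eta\in J_n\text{ for some }n\}.
\]
The ring $A_\Theta$ contains $f$ or $f^{-1}$ for each $f\in\Theta$, and $J_\Theta$ is an $A_\Theta$-module. We have $J_\Theta\cap K=V$ by \eqref{eqn:pairing} and the choice of $s$. Finally, $\sigma(f)s^n\eta=C(fs^{pn}\eta)$ shows that $\sigma$ preserves $J_\Theta$.
\end{proof}

\section{The finiteness theorem}
\label{s:finite}

\noindent
Theorem~\ref{thm:criterion} describes one condition in two ways. Condition (ii) is an infinite conjunction of inequalities. Condition (i) is, by Lemma~\ref{lemma:spread}, an infinite disjunction of conditions of finite type. Comparing the two gives a uniform level.

\subsection{A uniform level}

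\begin{thm}\label{thm:finite}
Let $S$ be of finite type over $k$, and let $(X/S,L,\sigma)$ be as in \S\ref{ss:constr}, with $\sigma$ a relative $F$-splitting. There is an integer $N$ such that, for every valued field $(K,V)$ and every $s\in S(K)$, the pair $(X_s,\sigma_s)$ has a good chart if and only if its invariants of level $N$ lie in $V$.
\end{thm}

Theorem~\ref{thm:intro-finite} follows by taking for the $j_i$, on each connected component of $S$, the functions given by generators of $k[T_N]^{G_N}$.

\begin{proof}
The condition is necessary for every $N$, by Theorem~\ref{thm:criterion}. To prove sufficiency, we may assume that $S=\Spec B$ is affine. Suppose that no $N$ works. Then for each $N$ there are a valued field $(K_N,V_N)$ and a point $s_N\colon B\to K_N$ whose invariants of level $N$ lie in $V_N$, but whose fiber has no good chart.

Let $(K,V)$ be the ultraproduct of the $(K_N,V_N)$ along a nonprincipal ultrafilter. It is again a valued field, and the $s_N$ define a point $s\colon B\to K$. Each invariant is an element of $B$ which $s_N$ sends into $V_N$ for all large $N$. So all invariants of $X_s$ lie in $V$. By Theorem~\ref{thm:criterion}, $X_s$ has a good chart.

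Take $D\to K$ and $c_i\in D$ as in Lemma~\ref{lemma:spread}. The $k$-algebras $B$ and $D$ are finitely presented. Choose sequences representing the images in $K$ of generators of $D$. For almost all $N$, they define a homomorphism $D\to K_N$ which extends $s_N$ and sends all $c_i$ into $V_N$. For such $N$ the fiber $X_{s_N}$ has a good chart, a contradiction.
\end{proof}

\section{Ampleness of the Hasse divisor}
\label{s:ample}

\noindent
Let $S$ be a reduced scheme of finite type over $k$. Let $f\colon X\to S$ be a smooth projective family of varieties with trivial canonical class, not necessarily $1$-ordinary. Let $L$ be a relatively ample line bundle, with constant Hilbert polynomial, satisfying \eqref{eqn:van}.

\subsection{Invariants as modular forms}
\label{ss:forms}

By Grauert's theorem, $\lambda=f_*\omega_{X/S}$ is a line bundle and $\omega_{X/S}=f^*\lambda$. A local generator $\eta$ of $\lambda$ turns the relative Cartier operator into a surjection
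\[
\sigma_\eta\colon F_{X/S,*}\cO_X\ra\cO_{X'}.
\]
For a unit $a$ on $S$, we have $\sigma_{a\eta}=a^{1-p}\sigma_\eta$.

Grade $k[T_N]^{G_N}$ by the degree in the second group of summands of $T_N$, which records $\sigma$. An invariant $I$ of degree $n$ then defines a global section
\begin{equation}\label{eqn:form}
I(X,L,\sigma_\eta)\,\eta^{(p-1)n}\in H^0(S,\lambda^{(p-1)n}).
\end{equation}
The element $(t,\ldots,t)\in G_N$ acts on the first group of summands by $t^{-1}$. Hence the invariants of degree zero are constant, and
\[
Q_N=\Proj k[T_N]^{G_N}
\]
is projective over $k$.

The coordinate on the summand $\Hom(W_0,W_0^{(1)})$ is an invariant of degree one. The corresponding section is the Hasse invariant $\Ha=\sigma_\eta(1)\eta^{p-1}$, and we denote the coordinate by $\Ha$ as well. Over $S^{\rm ord}=\{\Ha\neq 0\}$, the relative $F$-splitting is $\sigma=\sigma_\eta/\sigma_\eta(1)$. For homogeneous $I$ we therefore have
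\begin{equation}\label{eqn:ratio}
I(X,L,\sigma)=I/\Ha^{\deg I}\quad\text{on }S^{\rm ord}.
\end{equation}

\subsection{The invariants separate smooth fibers}

The following generation statement is of the type used in Patakfalvi's semipositivity theorems \cite{Patakfalvi}. On a fiber over $s\in S(k)$, we write $R$ for the section ring, and $\tau\colon R_{pm}\to R_m$ for the additive maps given by $\sigma_\eta$.

\begin{lemma}\label{lemma:gen}
After replacing $L$ by a power, there is $q=p^e>2$ such that for every $s\in S(k)$:
\begin{enumerate}[(a)]
\item $R$ is generated in degree one, with quadratic relations,
\item $\tau^e(gR_{q-2})=R_1$ for every nonzero $g\in R_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (a) holds for all large powers of $L$ \cite{Mumford}. By Serre vanishing for the vector bundle $\ker\sigma_\eta$, we may also assume that
\begin{equation}\label{eqn:surj}
\tau(R_{pm})=R_m\quad\text{for all }m\geq 1\text{ and all }s.
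\end{equation}

Fix $q_0=p^{e_0}>2L^d$. The divisor of a nonzero $g\in R_2$ has degree $2L^d$, so its multiplicity at every point $z$ is less than $q_0$. In particular $g\notin\fm_z^{[q_0]}$. On a smooth variety, the iterated Cartier operator generates the module of $p^{-e_0}$-linear maps. Hence
\[
F^{e_0}_*(L^{-2})\ra\cO_{X_s},\qquad b\mapsto\tau^{e_0}(gb),
\]
is a surjection of vector bundles.

The kernels of these surjections form a flat family, parametrized by the projective bundle of pairs $(s,[g])$. By Serre vanishing, there is an $m_0$, independent of $s$ and $g$, such that
\[
\tau^{e_0}(gR_{q_0m-2})=R_m\quad\text{for }m\geq m_0.
\]
Take $m=p^{e_1}\geq m_0$ and $e=e_0+e_1$, and apply \eqref{eqn:surj}.
\end{proof}

\begin{prop}\label{prop:separate}
Take $L$ and $q$ as in Lemma~\ref{lemma:gen}, and let $N\geq q$. Then the sections \eqref{eqn:form} of positive degree have no common zero, and so they define a morphism $S\to Q_N$. If $s,s'\in S(k)$ have the same image, then $(X_s,L_s)\simeq(X_{s'},L_{s'})$.
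\end{prop}

\begin{proof}
Multiplying $q$ elements of $W_1$, with a fixed bracketing, and then applying $e$ times the tensors which record $\sigma$, defines a $G_N$-equivariant polynomial map
\[
T_N\ra T'=\Hom(W_1^{\otimes q},W_1^{(e)}).
\]
It is homogeneous of degree $(q-1)/(p-1)$ for our grading. Scalars in $\GL(W_1)$ act trivially on $T'$. So homogeneous $\SL(W_1)$-invariants of $T'$ pull back to homogeneous $G_N$-invariants of $T_N$. Let $\pi_s\in T'$ be the point given by the fiber over $s$.

We claim that the $\SL(W_1)$-orbit of $\pi_s$ is closed. Consider a nontrivial one-parameter subgroup, acting on a basis $z_0,\ldots,z_r$ of $R_1$ with weights $a_0\geq\ldots\geq a_r$. Note that $a_0>a_r$. By Lemma~\ref{lemma:gen} with $g=z_0^2$, there is a monomial $z_{i_1}\cdots z_{i_q}$ divisible by $z_0$ whose image under $\tau^e$ has a nonzero coefficient of $z_r$. The corresponding coordinate of $\pi_s$ has weight
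\[
qa_r-(a_{i_1}+\cdots+a_{i_q})<0.
\]
So $\pi_s$ has no limit under any nontrivial one-parameter subgroup. The claim follows from the Hilbert--Mumford criterion \cite[Theorem~1.4]{Kempf}. Since $\pi_s\neq 0$, some invariant of positive degree does not vanish at $\pi_s$.

Now suppose that $s$ and $s'$ have the same image in $Q_N$. After rescaling the volume form on $X_{s'}$, all their invariants agree. Invariants separate closed orbits, so after a change of basis we have $\pi_s=\pi_{s'}$. By Lemma~\ref{lemma:gen}(b), the kernel of $W_1^{\otimes 2}\to R_2$ equals
\[
\{g:\pi_s(g\otimes W_1^{\otimes(q-2)})=0\}.
\]
By Lemma~\ref{lemma:gen}(a), this kernel determines the section ring.
\end{proof}

\subsection{The compactification}

\begin{thm}\label{thm:main}
Consider a modular family over $\cM$. Replace the polarization by a sufficiently large power, and then take $N$ sufficiently large.
\begin{enumerate}[(a)]
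\item The invariants define a quasi-finite morphism $M\to Q_N$. The normalization $\ov M$ in $k(M)$ of the closure of its image is a normal projective variety, and it contains $M$ as a dense open subset.
\item For $n$ sufficiently divisible, the pullback of $\cO_{Q_N}(n)$ to $\ov M$ is an ample line bundle extending $\lambda^{(p-1)n}$, and $\Ha^n$ extends to a section $h$ of it.
\item Let $(K,V)$ be a valued field and $x\in\cM(K)$. Then $X_x$ has ordinary reduction if and only if the induced map $\Spec V\to\ov M$ factors through the affine open subset $M^*=\{h\neq 0\}$.
\item If $\Ha\neq 0$, then $\Gamma(M^*,\cO)$ is the intersection of the valuation rings of $k(M)/k$ at which the geometric generic fiber has ordinary reduction. In particular, $M^*$ is independent of all choices.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a smooth surjection $S\to\cM$ from an affine scheme over which the polarization is represented by a line bundle $L$. Replace $L$ by a power satisfying \eqref{eqn:van} and Lemma~\ref{lemma:gen}. Take $N\geq q$ so large that Theorem~\ref{thm:finite} holds for the family over $S^{\rm ord}$.

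The sections \eqref{eqn:form} commute with base change and do not depend on the line bundle representing the polarization. So they descend to $\cM$. By Proposition~\ref{prop:separate} they define a morphism $\cM\to Q_N$, which factors through $M$.

A line bundle on a smooth projective variety over $k$ has only finitely many roots of a given order. Hence Proposition~\ref{prop:separate} and the definition of a modular family show that $M\to Q_N$ is quasi-finite. The algebraic space $M$ is normal and separated, so Zariski's main theorem gives (a). Since $\ov M\to Q_N$ is finite, (b) follows, and $M^*$ is affine.

The map $\Spec V\to\ov M$ factors through $M^*$ if and only if $\Ha(x)\neq 0$ and $(I/\Ha^{\deg I})(x)\in V$ for all homogeneous invariants $I$ of level $N$. If $\Ha(x)=0$, then $X_x$ is not $1$-ordinary and has no ordinary model. Otherwise, lift $x$ to $S^{\rm ord}(K)$. By \eqref{eqn:ratio} and Theorem~\ref{thm:finite}, the condition is equivalent to the existence of a good chart. By Theorem~\ref{thm:ordinary}, it is equivalent to ordinary reduction. This proves (c).

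Finally, the coordinate ring of a normal affine variety is the intersection of the valuation rings containing it. So (d) follows from (c).
\end{proof}

\begin{example}
Let $\cM$ be a component of the moduli space of principally polarized abelian varieties with full level structure of level at least $3$ and prime to $p$. Then $M^*$ is the ordinary locus of the normalized minimal compactification.

Both varieties are normal and affine, so it suffices to compare the divisorial valuations centered on them. At such a valuation, after a finite extension, the generic abelian variety extends to a semi-abelian scheme $G$. Write an invariant volume form on $G$ as $c\eta$, with $\eta$ as in \S\ref{s:ord}. The Hasse invariant of $G$ is then $c^{1-p}\in V$. If it is a unit, then an affine open subset of $G$ meeting the special fiber is a good chart. Conversely, a good chart descends to a discrete valuation ring and maps to the N\'eron model. So $c\eta$ is regular on it, and Theorem~\ref{thm:ordinary} gives $c\in V$. Hence $c^{1-p}$ is a unit.

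For elliptic curves, $M^*$ is the complement of the supersingular $j$-invariants in $\PP^1$.
\end{example}

\section{Applications to purity and isotriviality}

\noindent
Let $B$ be a normal variety, and let $X$ be a smooth projective family of $1$-ordinary varieties with trivial canonical class over a dense open subset $B^\circ$. We say that $X$ has ordinary reduction at a valuation of $k(B)/k$ if its geometric generic fiber does so for an extension of this valuation. By Theorems~\ref{thm:criterion} and~\ref{thm:ordinary}, the choice of extension does not matter.

\subsection{Purity}

\begin{cor}\label{cor:purity}
Suppose that $X$ has ordinary reduction at every prime divisor of $B$. Then all invariants of its $F$-splitting extend to regular functions on $B$, and $X$ has ordinary reduction at every valuation centered on $B$. If $X$ is pulled back from a modular family, then $B^\circ\to M$ extends to a morphism $B\to M^*$.
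\end{cor}

\begin{proof}
By Theorems~\ref{thm:criterion} and~\ref{thm:ordinary}, the invariants have no poles in codimension one. They are therefore regular on $B$, and the same theorems give the second assertion. For the last one, Theorem~\ref{thm:main}(c) shows that functions on $M^*$ pull back to functions without poles in codimension one.
\end{proof}

\subsection{Isotriviality}

\begin{cor}\label{cor:isotriv}
\begin{enumerate}[(a)]
\item In the situation of Corollary~\ref{cor:purity}, suppose that $\Gamma(B,\cO_B)=k$. Then all closed fibers of $X/B^\circ$ are isomorphic.
\item Let $f\colon\cX\to B$ be a flat projective morphism onto a proper variety, whose general fiber is a variety with trivial canonical class of dimension $d$. Suppose that Frobenius is bijective on $H^d(\cX_b,\cO_{\cX_b})$ for all $b\in B(k)$. Then all smooth closed fibers are isomorphic.
\end{enumerate}
\end{cor}

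\begin{proof}
For (a), choose $L$ and $N$ as in Proposition~\ref{prop:separate}. All the functions \eqref{eqn:ratio} extend to $B$, so they are constant. Hence $B^\circ\to Q_N$ is constant.

For (b), we may replace $B$ by its normalization. The smooth fibers are connected, and they have trivial canonical class by semicontinuity. The sheaf $R^df_*\cO_\cX$ commutes with base change, so by Nakayama's lemma the Frobenius map
\[
F_B^*R^df_*\cO_\cX\ra R^df_*\cO_\cX
\]
is surjective. Let $V$ be a valuation ring of an algebraic closure of $k(B)$ which contains $k$. Then Frobenius is surjective on $H^d(\cX_V,\cO)$, and hence bijective on its quotient $H(\cX_V)$, which is free of rank one. So $\cX_V$ is an ordinary model, and (a) applies.
\end{proof}

A smooth variety without nonzero global one-forms has only constant global functions. Thus part (a), with $B^\circ=B$, shows that the closed fibers of the families considered in \cite[\S 9]{AZ} are isomorphic as soon as they are $1$-ordinary. Simple connectivity of the base and the cohomological assumptions on the fibers are not needed for this.

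\end{document}
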